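\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\crk}{crk}

\title[Hooks and partial Aubert duals]{Hooks and partial Aubert duals of discrete series of $p$-adic groups and their covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

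\begin{abstract}
Let $G$ be a reductive $p$-adic group or a finite central cover of one. We attach to every discrete series representation $\delta$ of $G$ a weighted hyperplane arrangement, which can be read off from the Jacquet modules of $\delta$. Its weights add up to the corank of the cuspidal support. Its chambers parametrize irreducible representations, which are to $\delta$ what the generalized Steinberg representations are to the Steinberg representation. They are given by truncations of Aubert's alternating sum. Modulo the centre, the total Ext-space between two of them is a line, in degree equal to the weighted distance between the chambers. The same truncations send every irreducible tempered representation to zero or, up to sign, to an irreducible representation, and they preserve the commuting algebras of Knapp--Stein theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

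In this paper, we extend the theory of generalized Steinberg representations from the Steinberg representation to the entire discrete series. We work with a finite central cover $G$ of a connected reductive group over a non-archimedean local field. There is no condition on the residue characteristic or on the degree of the cover. The trivial cover is allowed, and to our knowledge the results are new in that case too. The terms ``discrete series'' and ``tempered'' are always meant up to twist by a character.

Induction from a supercuspidal representation of a maximal Levi subgroup is governed by the Harish-Chandra $\mu$-function, whose shape was determined for covers by Flikkema and Solleveld \cite{FS}. At a pole of $\mu$ there are two constituents, a discrete series and its Aubert dual. In corank $n$ the picture remains simple when the cuspidal support is regular \cite{Rod}. For instance, the Steinberg representation and the trivial representation are opposite vertices of a cube of $2^n$ generalized Steinberg representations. By theorems of Dat and Orlik \cite{Dat2,Orl}, the distance in this cube is the degree in which two of them have an extension. In general the cuspidal support of a discrete series is singular, and we ask what replaces the cube.

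Let us introduce the objects needed for the answer. Fix a cuspidal support $\fc$, that is, an orbit of cuspidal pairs $(L,\sigma)$ under the Weyl group $W$, and let $n$ be the corank of $L$. Let $\Theta$ be the real vector space of $W$-equivariant maps $\theta$ from $\fc$ to the span of the roots. If $\rho$ is an irreducible representation of a Levi subgroup $M$, with cuspidal support $(L,\sigma)\in\fc$, its \emph{slope} $\theta(\rho)$ is the component of $\theta(L,\sigma)$ orthogonal to the roots of $M$. The real parts of the central characters provide one element $\nu\in\Theta$, and Casselman's criterion describes the discrete series by the positivity of the $\nu$-slopes in the Jacquet modules. An irreducible representation which satisfies the same inequalities for $\theta$ will be called \emph{$\theta$-stable}.

For $\pi$ with cuspidal support $\fc$, consider the virtual representation
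\begin{equation}\label{eq:t}
t_\theta(\pi)=\sum_{P=MU\ \text{standard}}(-1)^{\crk M}\,\big[I_P\big((r_P\pi)_{<0}\big)\big].
\end{equation}
Here $(r_P\pi)_{<0}$ is the part of the Jacquet module whose slopes are combinations of the simple roots of $P$ with all coefficients strictly negative. The term with $P=G$ is $[\pi]$. For a discrete series $\delta$ we have $t_\nu(\delta)=[\delta]$, while $t_{-\nu}(\delta)$ is the full alternating sum which defines the Aubert dual \cite{Aub}.

\begin{thm}\label{thm:A}
For every discrete series $\delta$ with cuspidal support $\fc$ and every $\theta\in\Theta$, there is an irreducible representation $\delta_\theta$ such that $t_\theta(\delta)=\pm[\delta_\theta]$. For $\theta$ outside finitely many hyperplanes, $\delta\mapsto\delta_\theta$ is a bijection from these discrete series to the $\theta$-stable representations.
\end{thm}

Our main result describes how $\delta_\theta$ depends on $\theta$. Expand the Jacquet modules of $\delta$ in the basis of standard modules. If a discrete series $\omega$ of a Levi subgroup $M$ has a nonzero coefficient in one of them, we say that $(M,\omega)$ \emph{occurs} in $\delta$. Put
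\[
H_\omega=\{\theta\in\Theta:\theta(\omega)=0\}.
\]
A \emph{wall} of $\delta$ is a hyperplane $H$ which equals $H_\omega$ for some pair $(M,\omega)$ occurring in $\delta$. Its \emph{weight} $m(H)$ is the largest corank of such an $M$, and a pair for which this maximum is attained is a \emph{hook} of $\delta$.

\begin{thm}\label{thm:B}
Let $\delta$ be a discrete series whose cuspidal support has corank $n$.
\begin{enumerate}[(a)]
\item Every wall of $\delta$ has a unique hook up to conjugacy, and
\[
\sum_{H\ \mathrm{wall\ of}\ \delta}m(H)=n .
\]
\item The map $\theta\mapsto\delta_\theta$ induces a bijection from the chambers of the arrangement of walls to the set $\{\delta_\theta:\theta\in\Theta\}$. Opposite chambers correspond to Aubert dual representations.
\item Suppose that $G$ has compact centre and that $\theta,\theta'$ lie on no wall. Then
\[
\Ext^i_G(\delta_\theta,\delta_{\theta'})\cong
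\begin{cases}
\C&\text{if } i=\sum_{H\ \mathrm{separating}\ \theta,\theta'}m(H),\\
0&\text{otherwise.}
\end{cases}
\]
\end{enumerate}
\end{thm}

Part (c) holds for any centre with the variant of Ext from Paragraph \ref{par:known}. For the Steinberg representation the walls are $n$ coordinate hyperplanes, and we recover the cube. The word ``hook'' is suggested by affine Hecke algebras of type $C$, whose discrete series are described by partitions \cite{CKK}. From that point of view, part (a) is the analogue of the fact that a partition of $n$ has $n$ hooks. We will also see that a hook of weight one determines $\delta$ and is a pole of the $\mu$-function (Proposition \ref{prop:mu}).

Truncation is equally well behaved on the other tempered representations.

\begin{thm}\label{thm:C}
Let $P=MU$, let $\omega$ be a discrete series of $M$ with cuspidal support in $\fc$ and $\nu(\omega)=0$, and let $\theta\in\Theta$. If $\theta(\omega)\neq0$, then $t_\theta$ vanishes on all constituents of $I_P\omega$. If $\theta(\omega)=0$, then $I_P(\omega_\theta)$ is semisimple,
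\[
\End_G(I_P(\omega_\theta))\cong\End_G(I_P\omega),
\]
and $t_\theta$ gives, up to a common sign, a bijection from the irreducible constituents of $I_P\omega$ to those of $I_P(\omega_\theta)$.
\end{thm}

Thus the Knapp--Stein $R$-group of $\omega$, which is defined by the zeros of $\mu$ \cite{Li1,Luo}, also decomposes each of the representations $I_P(\omega_\theta)$.

Let us compare this with earlier work. For classical groups, M{\oe}glin \cite{Moe} introduced partial Aubert involutions and used them to construct the elementary Arthur packets from the discrete series, see also \cite[\S6]{Xu}. Her irreducibility theorem, which rests on the classification of the discrete series, is the closest predecessor of Theorem \ref{thm:A}. The idea of replacing real exponents by other functions is due to Dat \cite{Dat1}, who used valuations on the coefficient field. For general linear groups, stable representations are essentially the cuspidal modules attached to convex orders in \cite{KR,McN,TW}. For $\theta=-\nu$, Theorem \ref{thm:C} is the compatibility of $R$-groups with Aubert duality studied by Ban \cite{Ban}. We do not determine the Langlands parameters of the $\delta_\theta$, nor which of them are unitary.

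The proof runs as follows. In Section \ref{sec:trunc} we lift $t_\theta$ to a functor $T_\theta$ on the derived category. This adapts the usual proof of the Langlands classification, and we claim no originality for the method. The key property is that $T_{-\nu}T_\theta\delta\cong T_{-\nu}\delta$, so that Aubert duality factors through every truncation. In Section \ref{sec:stable} we show that stable representations have no extensions with other semistable representations. For $\theta=\nu$ this is a theorem of Meyer \cite{Mey}, see also \cite{OS}. The analytic methods used there are not available for general $\theta$, and we use Aubert's complex instead. It then follows that $T_\theta\delta$ can be no longer than the Aubert dual of $\delta$, which gives Theorem \ref{thm:A}. In Section \ref{sec:walls} we identify the walls and compute, by Serre duality, the cohomological shift across one wall. These shifts add up along line segments, and their total from $\nu$ to $-\nu$ is $n$. No classification of discrete series, types or Hecke algebras is used.

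\section{Notation}

\noindent
$G\to G'$: finite central cover of a connected reductive group over $F$\\
$P_0=M_0U_0$: minimal parabolic subgroup of $G$\\
$P=MU$, $\bar P=M\bar U$: opposite parabolic subgroups, always with $M\supset M_0$\\
$W$, $W_M$: Weyl groups of $G$ and $M$ with respect to $M_0$\\
$V=X^*(M_0')\otimes\R$, with a $W$-invariant inner product and simple roots $\Delta$\\
$V_M$: the subspace of $V$ fixed by $W_M$, with orthogonal projection $x\mapsto x_M$\\
$V_P^+$: the open cone of $\xi\in V_M$ with $\ip\alpha\xi>0$ for all roots $\alpha$ of $U$\\
$P_\xi=M_\xi U_\xi$: the unique parabolic subgroup $P$ with $\xi\in V_P^+$\\
$\crk M=\dim V_M-\dim V_G$: the corank of $M$\\
$G^1$: the subgroup generated by the compact subgroups, $\Lambda=G/G^1$\\
$a=\dim V_G$: the rank of the lattice $\Lambda$\\
$I_P$, $r_P$: normalized parabolic induction and Jacquet restriction\\
$\rho\le\pi$: $\rho$ is a constituent (irreducible subquotient) of $\pi$\\
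$\fc$: a $W$-orbit of cuspidal pairs $(L,\sigma)$, and $n=\crk L$\\
$\cR(M)$: finite length smooth complex $M$-representations whose constituents have cuspidal support in $\fc$\\
$\cD(M)$: the objects of the bounded derived category of smooth $M$-representations with cohomology in $\cR(M)$\\
$\Theta$: the space of $W$-equivariant maps $\fc\to V_G^\perp$\\
$\theta(\rho)=\theta(L,\sigma)_M$: the slope of an irreducible $\rho\in\cR(M)$ with support $(L,\sigma)$

\smallskip
If $\rho'$ is a constituent of a Jacquet module of $\rho$, or if $\rho$ is a constituent of a representation induced from $\rho'$, then $\theta(\rho)=\theta(\rho')_M$. We identify $V_L$ with $\Hom(L,\R_{>0})$ by $\chi\otimes s\mapsto|\chi|_F^s$. Then $\nu(L,\sigma)$ is the projection to $V_G^\perp$ of the absolute value of the central character of $\sigma$. By a constituent of a complex we mean a constituent of its cohomology.

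\section{Truncation of representations}\label{sec:trunc}

In this section, we construct the functor $T_\theta$ and show that it induces the map \eqref{eq:t} on the Grothendieck group.

\subsection{Known results}\label{par:known}

We use the following facts, for $G$ and for its Levi subgroups. For covers, the basic theory behind (R1) and (R2) is developed in \cite{BJ2,FP}.

\smallskip\noindent
(R1) The exact functor $I_P$ has left adjoint $r_P$ and right adjoint $r_{\bar P}$, and $r_P(\pi^\vee)\cong(r_{\bar P}\pi)^\vee$. The class $[I_P\tau]$ is the same for all $P$ with Levi factor $M$. For $Q$ with Levi factor $N$, the geometric lemma says that
\begin{equation}\label{eq:geom}
[r_QI_P\tau]=\sum_{w\in W_N\backslash W/W_M}[I_{N\cap wP}\,r_{wM\cap Q}(w\tau)].
\end{equation}

\noindent
(R2) The category of smooth representations is locally noetherian, of finite global dimension. All Ext-groups between irreducible representations with different cuspidal supports vanish. Hence $\cR(M)$ and $\cD(M)$ decompose as direct sums according to cuspidal support, and in particular according to slope.

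\smallskip\noindent
(R3) There is an exact autoequivalence $D$ of $\cR(G)$, which preserves cuspidal supports, such that $r_PD\cong Dr_{\bar P}$ and
\[
\Ext^i_G(\pi,\pi')^*\cong\Ext_G^{a+n-i}(\pi',D\pi)\qquad\text{for all } i\in\Z,\ \pi,\pi'\in\cR(G).
\]
It is the homological duality followed by the contragredient. See \cite{SS,BBK} for reductive groups and \cite[Theorems 1.2--1.4]{FP} for covers.

\smallskip\noindent
(R4) For $\pi\in\cR(G)$ there is an exact sequence in $\cR(G)$
\[
0\to\pi\to C^1\to\cdots\to C^n\to A\to0,\qquad C^j=\bigoplus I_Pr_P\pi ,
\]
where $P$ runs over the standard parabolic subgroups of corank $j$ \cite[Th\'eor\`eme 3.6 and erratum]{Aub}. The representation $A$ is the Aubert dual of $\pi$. The proof filters the Jacquet modules of the complex by Bruhat cells and evaluates the graded pieces with the geometric lemma. It therefore applies to covers without change, as is also noted in \cite{Li2}.

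\smallskip
To remove the contribution of the centre to the Ext-groups, we pass to $G^1$. For $X,Y\in\cD(G)$, the space
\[
\Ext^*_{G^1}(X,Y)\cong\Ext_G^*(X\otimes\C[\Lambda],Y)
\]
has finite total dimension, by (R2) and the admissibility of finite length representations. Let $E^i(X,Y)$ be the generalized eigenspace of the trivial character of $\Lambda$ in $\Ext^i_{G^1}(X,Y)$. These groups have long exact sequences in both variables. They equal $\Ext_G^i(X,Y)$ when the centre of $G$ is compact.

\begin{lem}\label{lem:E}
\begin{enumerate}[(a)]
\item $E^*(X,Y)$ vanishes if and only if $\Ext_G^*(X,Y)$ does. If $s$ and $t$ are the lowest and highest nonzero degrees of $E^*(X,Y)$, then those of $\Ext_G^*(X,Y)$ are $s$ and $t+a$.
\item If $X,Y$ are irreducible representations, then $E^0(X,Y)=\Hom_G(X,Y)$ and $E^t(X,Y)\cong\Ext_G^{t+a}(X,Y)$.
\item For $\pi,\pi'\in\cR(G)$ and $i>n$ we have $E^i(\pi,\pi')=0$.
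\end{enumerate}
\end{lem}
\begin{proof}
There is a spectral sequence $H^q(\Lambda,E^p(X,Y))\Rightarrow\Ext_G^{p+q}(X,Y)$. A nonzero unipotent $\Lambda$-module of finite dimension has nonzero cohomology in degrees $0$ and $a$, and none in higher degrees. The two corner terms survive, which gives (a). Irreducible objects of $\cR(G)$ have the same central character, and $Z(G)G^1$ has finite index in $G$ \cite[\S4.1]{FS}. So in case (b) the group $\Lambda$ acts through a finite quotient, hence trivially on $E^*(X,Y)$. Finally (c) follows from (a) and (R3).
\end{proof}

We write $X\perp Y$ if $\Ext^*_G(X,Y)=0$. This relation is not symmetric.

\subsection{Semistable representations}

\begin{defn}
An irreducible $\rho\in\cR(M)$ is \emph{$\theta$-semistable} if
\[
\ip{\theta(\rho')-\theta(\rho)}{\eta}\ge0\qquad\text{for all }\eta\in V\text{ and }\rho'\le r_{M\cap P_\eta}\rho .
\]
It is \emph{$\theta$-stable} if moreover the inequality is strict whenever $M\not\subset M_\eta$. An object of $\cD(M)$ is $\theta$-semistable if all its constituents are.
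\end{defn}

Irreducible representations of $G$ have slope $0$. The definition for $M$ is the definition for the group $M$ itself, with the cuspidal support of $\rho$ in place of $\fc$ and with $\theta-\theta(\rho)$ in place of $\theta$. In this way all results about $G$ apply to Levi subgroups.

The cone $V_P^+$ of a proper parabolic subgroup is the sum of the cones of the maximal ones containing it, so it suffices to test the latter. Hence, for irreducible $\pi\in\cR(G)$, the set
\[
C(\pi)=\{\theta\in\Theta:\pi\text{ is }\theta\text{-stable}\}
\]
is defined by finitely many strict linear inequalities, and the corresponding weak inequalities define semistability. We call $\pi$ \emph{stable} if $C(\pi)\ne\emptyset$.

By Casselman's criterion \cite{Wal,BJ2}, $\pi$ is $\nu$-stable if and only if it is a discrete series, and $\nu$-semistable if and only if it is tempered. By (R3), $\pi$ is $\theta$-(semi)stable if and only if $D\pi$ is $(-\theta)$-(semi)stable. By (R1), this is also equivalent to $\pi^\vee$ being $\theta^\vee$-(semi)stable, where $\theta^\vee(L,\sigma^\vee)=-\theta(L,\sigma)$. Frobenius reciprocity and (R2) show, for irreducible $\rho\in\cR(M)$:
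\begin{equation}\label{eq:perp}
\text{if }\ip{\theta(\rho)}{\xi}<0\text{ for some }\xi\in V_P^+,\text{ then }X\perp I_P\rho\text{ for all }\theta\text{-semistable }X.
\end{equation}

Fix $\theta\in\Theta$. For $\lambda\in V$ and $X\in\cD(G)$, let $R_\lambda X$ be the summand of slope $\lambda$ in $r_{P_{-\lambda}}X$. For $\theta=\nu$, the next two lemmas are familiar steps in the Langlands classification, compare \cite{BJ1,Dat1}.

\begin{lem}\label{lem:ind}
Let $\tau\in\cR(M)$ be irreducible and $\theta$-semistable of slope $\lambda$, and let $P$ have Levi factor $M$.
\begin{enumerate}[(a)]
\item If $\rho$ is a constituent of the term $w$ in \eqref{eq:geom}, with $Q=P_\xi$, then $\ip{\theta(\rho)}\xi\ge\ip{w\lambda}\xi$. The inequality is strict if $\tau$ is $\theta$-stable and $wM\not\subset M_\xi$. In particular $I_P\tau$ is $\theta$-semistable if $\lambda=0$.
\item Suppose that $M=M_\lambda$. Then $R_\lambda I_P\tau\cong\tau$, and $R_{\lambda'}I_P\tau=0$ whenever $\|\lambda'\|\ge\|\lambda\|$ and $\lambda'\notin W\lambda$.
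\end{enumerate}
\end{lem}
\begin{proof}
(a) The representation $\rho$ is a constituent of a representation induced from some $\rho'\le r_{wM\cap P_\xi}(w\tau)$. As $\xi\in V_{M_\xi}$, we have $\ip{\theta(\rho)}\xi=\ip{\theta(\rho')}\xi$. Now apply the definition to $w\tau$, which has slope $w\lambda$.

(b) Suppose that the term $w$ contributes to $R_{\lambda'}I_P\tau$. Part (a) with $\xi=-\lambda'$ gives $\|\lambda'\|^2\le\ip{w\lambda}{\lambda'}$. If $\|\lambda'\|\ge\|\lambda\|$, this forces $\lambda'=w\lambda$. For $\lambda'=\lambda$ we get $w\in W_M$, and that term is $\tau$.
\end{proof}

\begin{lem}\label{lem:kempf}
Every irreducible $\pi\in\cR(G)$ embeds in $I_{P_{-\lambda}}\tau$, for some $\lambda\in V$ and some irreducible $\theta$-semistable $\tau\in\cR(M_\lambda)$ of slope $\lambda$. The orbit $W\lambda$ is determined by $\pi$.
\end{lem}
\begin{proof}
We use an optimization in the style of Kempf \cite{Kem}. Among the triples $(Q,\rho,\xi)$ with $\rho\le r_Q\pi$ and $\xi\in\overline{V_Q^+}$, choose one which minimizes
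\[
\phi=\ip{\theta(\rho)}\xi+\|\xi\|^2/2 .
\]
Without changing $\phi$, we may replace $Q$ by $P_\xi\supset Q$, and $\rho$ by a constituent of $r_{P_\xi}\pi$ which has $\rho$ in its Jacquet module. Then $\xi$ lies in the open cone $V_Q^+$, and minimality gives $\xi=-\lambda$ with $\lambda=\theta(\rho)$. We may take for $\rho$ an irreducible quotient $\tau$ of $R_\lambda\pi$, so that $\pi\subset I_{P_{-\lambda}}\tau$.

For $\eta\in V$ and small $\epsilon>0$ we have $P_{\xi+\epsilon\eta}=(M_\xi\cap P_\eta)U_\xi$. If $\rho'\le r_{M_\xi\cap P_\eta}\tau$, then the value at the triple $(P_{\xi+\epsilon\eta},\rho',\xi+\epsilon\eta)$ is
\[
\phi+\epsilon\ip{\theta(\rho')-\lambda}\eta+O(\epsilon^2).
\]
So $\tau$ is semistable. If $\lambda'$ is another solution, then both $R_\lambda\pi$ and $R_{\lambda'}\pi$ are nonzero, and Lemma \ref{lem:ind}.b shows that $\lambda'\in W\lambda$.
\end{proof}

We call $W\lambda$ the \emph{type} of $\pi$. It is $\{0\}$ exactly when $\pi$ is semistable. By Lemma \ref{lem:ind}.b, $R_\lambda\pi\cong\tau$, and every constituent of $I_{P_{-\lambda}}\tau$ has type $W\lambda$ or a type of strictly smaller norm.

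\subsection{The truncation functor}

\begin{prop}\label{prop:trunc}
Every $X\in\cD(G)$ fits in an exact triangle $T_\theta X\to X\to Y\to$ in which $T_\theta X$ is $\theta$-semistable, and $Y$ is a successive extension of shifts of representations $I_{P_{-\lambda}}\tau$ such that
\begin{enumerate}[(i)]
\item $\tau\in\cR(M_\lambda)$ is irreducible and $\theta$-semistable, of slope $\lambda\ne0$;
\item $\tau$ has the same cuspidal support as some constituent of $r_{P_{-\lambda}}X$.
\end{enumerate}
\end{prop}
\begin{proof}
List the nonzero types as $W\lambda_1,\dots,W\lambda_l$, by non-increasing norm. We construct morphisms $X=X_0\leftarrow X_1\leftarrow\cdots\leftarrow X_l$ such that $X_j$ has no constituents of the first $j$ types. Given $X_{j-1}$, put
\[
Z_j=R_{\lambda_j}X_{j-1},\qquad Y_j=I_{P_{-\lambda_j}}Z_j .
\]
By Lemma \ref{lem:ind}.b, only the constituents of type $W\lambda_j$ contribute to $Z_j$. So $Z_j$ is semistable of slope $\lambda_j$, and by the same lemma the counit $R_{\lambda_j}Y_j\to Z_j$ is an isomorphism. Hence the morphism $X_{j-1}\to Y_j$ given by adjunction becomes an isomorphism after applying $R_{\lambda_j}$. Complete it to a triangle $X_j\to X_{j-1}\to Y_j\to$. Then $R_{\lambda_j}X_j=0$, so $X_j$ has no constituent of type $W\lambda_j$. The earlier types occur neither in $X_{j-1}$ nor in $Y_j$.

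Put $T_\theta X=X_l$. The cone $Y$ is a successive extension of the $Y_j$, and it remains to prove (ii) for the constituents of $Z_j$. Take the summand of $Z_j$ belonging to one cuspidal support which appears in it, and let $\tau$ be an irreducible subrepresentation of its lowest cohomology. Then $\Ext^*(\tau,Z_j)\ne0$. Put $S=I_{P_{\lambda_j}}\tau$. For $i<j$ we have $R_{\lambda_i}S=0$, so $S\perp Y_i$. By second adjointness
\[
\Ext^*(\tau,r_{P_{-\lambda_j}}X)\cong\Ext_G^*(S,X)\cong\Ext_G^*(S,X_{j-1})\cong\Ext^*(\tau,Z_j)\neq0 .
\]
In view of (R2), this proves (ii).
\end{proof}

By \eqref{eq:perp}, we have $X'\perp Y$ for all $\theta$-semistable $X'$. Consequently $T_\theta$ is a triangulated functor, right adjoint to the inclusion of the $\theta$-semistable objects in $\cD(G)$, and the triangle is characterized by this orthogonality. The representations $I_P\rho$ in \eqref{eq:perp} are killed by $T_\theta$. The purpose of condition (ii) is the following consequence.

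\begin{cor}\label{cor:comp}
Let $\pi$ be $\theta'$-stable and let $\theta''=s\theta-t\theta'$, with $s,t\ge0$ not both zero. Then $T_{\theta''}T_\theta\pi\cong T_{\theta''}\pi$.
\end{cor}
\begin{proof}
For $\tau$ as in Proposition \ref{prop:trunc} with $X=\pi$, conditions (i) and (ii) give $\ip{\theta(\tau)}{-\lambda}<0<\ip{\theta'(\tau)}{-\lambda}$. Hence $\ip{\theta''(\tau)}{-\lambda}<0$, and $T_{\theta''}Y=0$ by \eqref{eq:perp}.
\end{proof}

\subsection{A formula in the Grothendieck group}

The cancellation in the next proof is the one behind Arthur's truncation operator \cite[\S1]{Art}.

\begin{prop}\label{prop:formula}
For $\pi\in\cR(G)$ we have $[T_\theta\pi]=t_\theta(\pi)$.
\end{prop}
\begin{proof}
Write $v=t_\theta(\pi)$. We first show that $R_\lambda v=0$ for $\lambda\ne0$. After conjugation, $\xi=-\lambda$ is dominant. Let $\Delta_\xi\subset\Delta$ be the set of simple roots of $M_\xi$, and let $P_J$ be the standard parabolic subgroup associated to $J\subset\Delta$. We expand $r_{P_\xi}v$ by \eqref{eq:geom}, with representatives of minimal length. Fix $w$ with $w^{-1}\Delta_\xi>0$ and put
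\[
S=\{\alpha\in\Delta:w\alpha>0\},\qquad S_0=\Delta\cap w^{-1}\Delta_\xi\subset S .
\]
Fix also $K\subset S_0$ and $\rho\le r_{P_K}\pi$, and write $\theta(\rho)=\sum_{\alpha\in\Delta}c_\alpha\alpha$. The representation of $M_\xi$ induced from $w\rho$ appears with the coefficient $\sum_J(-1)^{|\Delta\setminus J|}$, where
\[
K\subset J\subset K\cup(S\setminus S_0)\quad\text{and}\quad c_\alpha<0\text{ for all }\alpha\notin J .
\]
If $c_\alpha<0$ for some $\alpha\in S\setminus S_0$, then adding or removing $\alpha$ cancels the terms in pairs. So a nonzero coefficient requires $c_\alpha\ge0$ on $S\setminus S_0$ and $c_\alpha<0$ outside $S$. In that case all terms of $\sum_\alpha c_\alpha\ip{w\alpha}\xi=\ip{\theta(w\rho)}\xi$ are nonnegative, and the induced representation does not have slope $\lambda$. Thus $R_\lambda v=0$.

By the proof of Proposition \ref{prop:trunc}, $v-T_\theta v=\sum_jI_{P_{-\lambda_j}}z_j$, where $z_j$ is a virtual semistable representation of slope $\lambda_j$. The functors $R_{\lambda_j}$ kill the left hand side. Applying them for $j=1,2,\dots$ and using Lemma \ref{lem:ind}.b, we find that all $z_j$ vanish. So $v=T_\theta v$. Finally $T_\theta v=[T_\theta\pi]$, because $T_\theta$ kills the terms of \eqref{eq:t} with $P\ne G$.
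\end{proof}

\section{Stable representations and their companions}\label{sec:stable}

In this section, we prove Theorems \ref{thm:A} and \ref{thm:C}.

\subsection{Extensions of stable representations}

\begin{prop}\label{prop:rigid}
Let $\pi$ be $\theta$-stable and let $\kappa\in\cR(G)$ be irreducible and $\theta$-semistable. If $\kappa\not\cong\pi$, then $\pi\perp\kappa$ and $\kappa\perp\pi$. Moreover $E^*(\pi,\pi)=\C$, in degree $0$.
\end{prop}
\begin{proof}
Let $P\ne G$ and $\xi\in V_P^+$. The slopes in $r_P\pi$ are positive on $\xi$, while those in $r_{\bar P}\kappa$ are not. By second adjointness, $I_Pr_P\pi\perp\kappa$. Now (R4) gives
\[
E^i(\pi,\kappa)\cong E^{i+n}(A,\kappa),
\]
which vanishes for $i>0$ by Lemma \ref{lem:E}.c. In degree $0$ we get $\Hom_G(\pi,\kappa)$. For the other order, use $\Ext_G^*(\kappa,\pi)\cong\Ext_G^*(\pi^\vee,\kappa^\vee)$.
\end{proof}

It follows that every $\theta$-semistable $X\in\cD(G)$ decomposes as
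\begin{equation}\label{eq:split}
X=X'\oplus\bigoplus\nolimits_{\pi\ \theta\text{-stable}}X_\pi ,
\end{equation}
where all constituents of $X_\pi$ are isomorphic to $\pi$, and $X'$ has no $\theta$-stable constituents. The length of $H^i(X_\pi)$ is $\dim E^i(\pi,X)$. In particular, a $\theta$-stable constituent of a $\theta$-semistable representation is both a subrepresentation and a quotient of it.

\begin{lem}\label{lem:support}
Let $\kappa\in\cR(G)$ be irreducible and $\theta$-semistable.
\begin{enumerate}[(a)]
\item All constituents of slope $0$ in the Jacquet modules of $\kappa$ are $\theta$-semistable.
\item There are $P=MU$ and a $\theta$-stable $\omega\in\cR(M)$ of slope $0$ such that $\kappa\subset I_P\omega$. We have $M=G$ if and only if $\kappa$ is $\theta$-stable.
\item If $Q$ has Levi factor $N$ and $\rho\le r_Q\kappa$ has slope $0$, then $\crk N\le\crk M$. In case of equality, $(N,\rho)$ is $W$-conjugate to $(M,\omega)$.
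\end{enumerate}
\end{lem}
\begin{proof}
Let $\rho\le r_P\kappa$ have slope $0$, let $\xi\in V_P^+$ and let $\rho'\le r_{M\cap P_\eta}\rho$. For small $\epsilon>0$, put $P'=P_{\xi+\epsilon\eta}$. Then $\rho'\le r_{P'}\kappa$, so
\[
0\le\ip{\theta(\rho')}{\xi+\epsilon\eta}=\epsilon\ip{\theta(\rho')}\eta .
\]
This proves (a). In case of equality, $\theta(\rho')$ is nonnegative on the open cone $V_{P'}^+$ and vanishes at one of its points, so $\theta(\rho')=0$. Take $P$ minimal such that $r_P\kappa$ has a nonzero summand of slope $0$. Then the constituents of that summand are $\theta$-stable, and any irreducible quotient $\omega$ of it satisfies (b). Part (c) follows from Lemma \ref{lem:ind}.a, applied to $I_P\omega$.
\end{proof}

We call $(M,\omega)$ the \emph{$\theta$-support} of $\kappa$. By (c) it is unique up to conjugacy.

We say that $\theta$ is \emph{generic} if, for every Levi subgroup $M$ and every irreducible $\rho\in\cR(M)$, the equality $\theta(\rho)=0$ implies that $\theta'(\rho)=0$ for all $\theta'\in\Theta$. The generic elements form the complement of finitely many proper subspaces.

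\begin{lem}\label{lem:orth}
Let $\theta$ be generic, let $X\in\cR(G)$ be $\theta$-semistable without $\theta$-stable constituents, and let $\pi$ be $\theta'$-stable for some $\theta'$. Then $X\perp\pi$ and $\pi\perp X$.
\end{lem}
\begin{proof}
Let $(r_{\bar P}X)_0$ be the summand of $\theta$-slope $0$. Second adjointness gives a map
\[
B=\bigoplus\nolimits_{P\ne G}I_P\big((r_{\bar P}X)_0\big)\longrightarrow X .
\]
For an irreducible quotient $\kappa$ of $X$, Lemma \ref{lem:support}.b provides $P\ne G$ with $(r_{\bar P}\kappa)_0\ne0$, so the composite $B\to\kappa$ is nonzero. Hence $B\to X$ is surjective.

By Lemmas \ref{lem:support}.a and \ref{lem:ind}.a, $B$ is $\theta$-semistable. A $\theta$-stable constituent would embed in $B$, and would then have slope $0$ in a proper Jacquet module. So there are none, and the kernel $X_1$ of $B\to X$ satisfies the same hypotheses as $X$.

Since $\theta$ is generic, $(r_{\bar P}X)_0$ also has $\theta'$-slope $0$. That slope does not appear in $r_{\bar P}\pi$, so $B\perp\pi$. Thus $\Ext_G^i(X,\pi)\cong\Ext_G^{i-1}(X_1,\pi)$, and $X\perp\pi$ follows by induction on $i$. The other statement follows by taking contragredients.
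\end{proof}

\subsection{Irreducibility of the truncation}

We start with the truncation in the opposite direction.

\begin{lem}\label{lem:anti}
Let $\pi$ be $\theta$-stable. Then $T_{-\theta}\pi\cong(D^{-1}\pi)[-n]$.
\end{lem}
\begin{proof}
Let $\kappa$ be irreducible and $(-\theta)$-semistable. Then $D\kappa$ is $\theta$-semistable and
\[
\Ext_G^i(\kappa,T_{-\theta}\pi)\cong\Ext_G^i(\kappa,\pi)\cong\Ext_G^{a+n-i}(\pi,D\kappa)^* .
\]
By Proposition \ref{prop:rigid}, this vanishes unless $\kappa$ is the $(-\theta)$-stable representation $D^{-1}\pi$. In that case the extreme degrees are $n$ and $a+n$, and the top group has dimension one. So $E^*(\kappa,T_{-\theta}\pi)$ is $\C$ in degree $n$, by Lemma \ref{lem:E}. Now decompose $T_{-\theta}\pi$ as in \eqref{eq:split}. The summand $X'$ vanishes, for otherwise an irreducible subrepresentation of its lowest cohomology would have a nonzero Ext-group with it.
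\end{proof}

\begin{thm}\label{thm:irr}
Let $\pi$ be stable and let $\theta\in\Theta$. Then $T_\theta\pi\cong\pi_\theta[-k]$ for an irreducible representation $\pi_\theta$ and an integer $k$. If $\theta$ is generic, $\pi_\theta$ is $\theta$-stable. In general, for $\theta'\in C(\pi)$ and small $\epsilon>0$, we have $T_\theta\pi\cong T_{\theta+\epsilon\theta'}\pi$ and $\pi_\theta$ is $(\theta+\epsilon\theta')$-stable.
\end{thm}
\begin{proof}
First let $\theta$ be generic, and decompose $X=T_\theta\pi$ as in \eqref{eq:split}. If $X'\ne0$, an irreducible subrepresentation $\kappa$ of its lowest cohomology satisfies $\Ext_G^*(\kappa,\pi)\cong\Ext_G^*(\kappa,X)\ne0$, against Lemma \ref{lem:orth}. So $X=\bigoplus X_\kappa$, with $\kappa$ running over the $\theta$-stable representations.

Choose $\theta'\in C(\pi)$ and write $T=T_{-\theta'}$. By Corollary \ref{cor:comp} and Lemma \ref{lem:anti},
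\begin{equation}\label{eq:one}
\bigoplus\nolimits_\kappa TX_\kappa\cong T\pi\cong(D^{-1}\pi)[-n].
\end{equation}
The same two results, applied to $\kappa$, give $T_{-\theta}T\kappa\cong T_{-\theta}\kappa\ne0$. Hence $T\kappa\ne0$.

Let $s'\le t'$ be the extreme degrees in which $T\kappa$ has cohomology. On the representations all of whose constituents are isomorphic to $\kappa$, the functor $H^{s'}T$ is left exact and $H^{t'}T$ is right exact. So neither of them kills a nonzero object. If $X_\kappa\ne0$ has extreme degrees $s\le t$, it follows that $TX_\kappa$ has nonzero cohomology in the degrees $s+s'$ and $t+t'$. By \eqref{eq:one}, exactly one $X_\kappa$ is nonzero, and for this one $s=t$ and $s'=t'$. Then $H^{s'}T$ is exact, and it sends $H^s(X_\kappa)$ to an irreducible representation. Therefore $H^s(X_\kappa)\cong\kappa$, which settles the generic case.

Now let $\theta$ be arbitrary. For small $\epsilon>0$, every $(\theta+\epsilon\theta')$-semistable object is $\theta$-semistable. With Corollary \ref{cor:comp} we obtain
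\[
T_\theta\pi\cong T_\theta T_{\theta+\epsilon\theta'}\pi\cong T_{\theta+\epsilon\theta'}\pi .
\]
If $\theta'$ is generic, so is $\theta+\epsilon\theta'$, and the first case applies. The set of $\theta'$ such that $\theta+\epsilon\theta'\in C(\pi_\theta)$ for all small $\epsilon>0$ is convex. It contains the generic points of the open cone $C(\pi)$, so it contains $C(\pi)$.
\end{proof}

Let $K_{\rm ind}$ be the subgroup of the Grothendieck group of $\cR(G)$ generated by the classes $[I_P\rho]$ with $P\ne G$. We call two stable representations \emph{companions} if their classes agree up to sign modulo $K_{\rm ind}$. By Proposition \ref{prop:trunc}, every $\pi_\theta$ is a companion of $\pi$. We also put
\[
e_\pi(X)=\sum\nolimits_i(-1)^i\dim E^i(\pi,X).
\]

\begin{prop}\label{prop:comp}
Let $\pi$ be $\theta$-stable and let $\pi'$ be stable.
\begin{enumerate}[(a)]
\item The functional $e_\pi$ vanishes on $K_{\rm ind}$.
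\item The following are equivalent: $\pi$ and $\pi'$ are companions; $E^*(\pi,\pi')\ne0$; $\pi\cong\pi'_\theta$. In that case $E^*(\pi,\pi')$ is one-dimensional, in a degree $k(\pi,\pi')$ such that $T_\theta\pi'\cong\pi[-k(\pi,\pi')]$.
\item If $\pi$ and $\pi'$ are companions, then $e_{\pi'}=\pm e_\pi$.
\item Exactly one companion of $\pi$ is a discrete series, namely $\pi_\nu$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $\rho\in\cR(M)$ be irreducible, with $M\ne G$, and let $\xi\in V_P^+$. Replacing $P$ by $\bar P$ if necessary, which does not change $[I_P\rho]$, we may assume that $\ip{\theta(\rho)}\xi\le0$. Then $\pi\perp I_P\rho$.

(b) We have $E^*(\pi,\pi')\cong E^*(\pi,T_\theta\pi')$. So Theorem \ref{thm:irr} and Proposition \ref{prop:rigid} give the equivalence of the last two conditions, as well as the final statement. The third condition implies the first. The first implies the second, since $e_\pi(\pi')=\pm e_\pi(\pi)=\pm1$ by (a).

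(c) We may take $\theta\in C(\pi)$ generic. By (a) and Proposition \ref{prop:trunc}, it suffices to compare the functionals on the irreducible $\theta$-semistable representations. By Lemma \ref{lem:orth} and (b), both vanish on all of these except $\pi$, where their values are $\pm1$.

(d) Suppose that the tempered representation $\pi_\nu$ is not a discrete series. Then $\pi_\nu\subset I_P\omega$ with $P\ne G$, where $\omega$ is a discrete series and $\nu(\omega)=0$. Up to a twist by a character of $G$, both $I_P\omega$ and $I_{\bar P}\omega$ are unitary. So they are semisimple, and isomorphic by (R1). Hence $\omega$ is a constituent of both $r_P\pi_\nu$ and $r_{\bar P}\pi_\nu$. That is impossible, because $\pi_\nu$ is stable. Uniqueness follows from (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first statement combines Proposition \ref{prop:formula} with Theorem \ref{thm:irr}. For generic $\theta$, Proposition \ref{prop:comp} shows that $\delta\mapsto\delta_\theta$ and $\pi\mapsto\pi_\nu$ are mutually inverse.
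\end{proof}

\subsection{Tempered representations}

\begin{proof}[Proof of Theorem \ref{thm:C}]
As we just saw, $I_P\omega$ is semisimple, and up to isomorphism it does not depend on $P$. If $\theta(\omega)\ne0$, we can therefore choose $P$ so that \eqref{eq:perp} applies. Then $T_\theta$ kills $I_P\omega$ and all its summands.

Suppose that $\theta(\omega)=0$. Write $\kappa=\omega_\theta$, and let
\[
\kappa[-k]\xrightarrow{\;u\;}\omega\longrightarrow Y\longrightarrow
\]
be the truncation triangle for $M$. By Lemma \ref{lem:ind}.a, $I_P\kappa$ is $\theta$-semistable. By Frobenius reciprocity and Lemma \ref{lem:support}.a, $X\perp I_PY$ for every $\theta$-semistable $X$. Hence
\[
T_\theta I_P\omega\cong I_P\kappa[-k].
\]
In particular $I_P\kappa\cong I_{\bar P}\kappa$.

We claim that $Y\perp\tau$ for every irreducible tempered $\tau$ with the same cuspidal support as $\omega$. First let $\tau\not\cong\omega$. Then $\omega\perp\tau$ by Proposition \ref{prop:rigid}. Also $\kappa\perp\tau$, because $\Ext_M^*(\kappa,\tau)\cong\Ext_M^*(\tau^\vee,T_\nu\kappa^\vee)$ and $T_\nu\kappa^\vee$ is a shift of $\omega^\vee$. Next let $\tau=\omega$, and consider the maps
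\[
E^*(\omega,\omega)\xrightarrow{\;u^*\;}E^*(\kappa[-k],\omega)\xleftarrow{\;u_*\;}E^*(\kappa[-k],\kappa[-k]).
\]
The outer spaces are spanned by the identity morphisms, which have the same image, and $u_*$ is bijective. So $u^*$ is bijective, which proves the claim.

By second adjointness and Lemma \ref{lem:support}.a for $\nu$, the claim gives $I_PY\perp I_P\omega$. Therefore $T_\theta$ induces an isomorphism
\begin{equation}\label{eq:End}
\End_G(I_P\omega)\cong\Hom_{\cD(G)}(I_P\kappa[-k],I_P\omega)\cong\End_G(I_P\kappa).
\end{equation}
Write $I_P\omega=\bigoplus\pi_i$ with $\pi_i$ irreducible. Then $I_P\kappa=\bigoplus N_i$ with $N_i=T_\theta\pi_i[k]$. By \eqref{eq:End}, each $N_i$ is nonzero, and every nonzero map $N_i\to N_j$ is an isomorphism.

It remains to see that $N_i$ is irreducible. Let $\pi$ be an irreducible quotient of it, so that $\kappa\subset r_{\bar P}\pi$. For $\theta+\epsilon\nu$ the representation $\kappa$ is stable of slope $0$, and hence $\pi$ is semistable. By Lemma \ref{lem:support}.a and \eqref{eq:split} for $M$, $\kappa$ is also a quotient of $r_{\bar P}\pi$. Thus $\pi\subset I_{\bar P}\kappa\cong I_P\kappa$. We obtain a nonzero map $N_i\to\pi\to N_j$ for some $j$. It is an isomorphism, so $N_i\cong\pi$.
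\end{proof}

\section{Walls and hooks}\label{sec:walls}

In this section, we fix a discrete series $\delta\in\cR(G)$ and prove Theorem \ref{thm:B}.

Let $\omega\in\cR(M)$ be a discrete series. By Propositions \ref{prop:rigid} and \ref{prop:comp}.a, $e_\omega$ takes the value $1$ on $\omega$ and vanishes on all other standard modules. Hence $(M,\omega)$ occurs in $\delta$ if and only if $e_\omega(r_P\delta)\ne0$ for some $P$ with Levi factor $M$.

\subsection{The chambers}

Let $H\subset\Theta$ be a linear hyperplane. We call $\theta_0\in H$ \emph{general} if, for every irreducible $\rho$ in any $\cR(M)$, the equality $\theta_0(\rho)=0$ implies that $\theta(\rho)=0$ for all $\theta\in H$. Such points are dense in $H$, and they lie on no wall other than possibly $H$.

\begin{lem}\label{lem:wall}
Let $\theta_0$ be a general point of a hyperplane $H$, and let $(M,\omega_0)$ be the $\theta_0$-support of $\delta_{\theta_0}$. Then $H$ is a wall of $\delta$ if and only if $M\ne G$. In that case $m(H)=\crk M$, and the hooks for $H$ are the conjugates of $(M,\omega)$, where $\omega$ is the discrete series companion of $\omega_0$.
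\end{lem}
\begin{proof}
Let $Y$ be the cone of $T_{\theta_0}\delta\to\delta$. Let $Q$ have Levi factor $N$, and let $\omega'\in\cR(N)$ be a discrete series with $\theta_0(\omega')=0$. The representation $I_{\bar Q}(\omega'_{\theta_0})$ is $\theta_0$-semistable, so $I_{\bar Q}(\omega'_{\theta_0})\perp Y$, which means that $\omega'_{\theta_0}\perp r_QY$. With Proposition \ref{prop:comp}.c we deduce that
\begin{equation}\label{eq:e}
e_{\omega'}(r_Q\delta)=\pm e_{\omega'}(r_Q\delta_{\theta_0}).
\end{equation}

Suppose that $(N,\omega')$ occurs in $\delta$ and that $H_{\omega'}=H$. Then $N\ne G$. By \eqref{eq:e}, for some $Q$ there is $\rho\le r_Q\delta_{\theta_0}$ with $e_{\omega'}(\rho)\ne0$. This $\rho$ has the cuspidal support of $\omega'$, so it has $\theta_0$-slope $0$. Lemma \ref{lem:support}.c gives $\crk N\le\crk M$, and in particular $M\ne G$. In case of equality $(N,\rho)$ is conjugate to $(M,\omega_0)$, and by Proposition \ref{prop:comp} the pair $(N,\omega')$ is conjugate to $(M,\omega)$.

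Conversely, suppose that $M\ne G$ and $\delta_{\theta_0}\subset I_P\omega_0$. By Lemma \ref{lem:support}.a and Proposition \ref{prop:rigid}, $e_{\omega_0}(r_P\delta_{\theta_0})$ is the multiplicity of $\omega_0$ in $r_P\delta_{\theta_0}$, which is positive. Since $e_\omega=\pm e_{\omega_0}$, \eqref{eq:e} shows that $(M,\omega)$ occurs in $\delta$. We have $H_\omega\supset H$ because $\theta_0$ is general, and $H_\omega\ne\Theta$ because $\delta_{\theta_0}$ is stable. So $H_\omega=H$.
\end{proof}

\begin{prop}\label{prop:chambers}
The map $\pi\mapsto C(\pi)$ is a bijection from the companions of $\delta$ to the chambers of the arrangement of walls. For $\theta\in C(\pi)$ we have $\delta_\theta\cong\pi$.
\end{prop}
\begin{proof}
The last statement is part of Proposition \ref{prop:comp}.b. It shows that the cones of distinct companions are disjoint.

If $C(\pi)$ met a wall, it would contain a general point $\theta_0$ of that wall. Then $\delta_{\theta_0}\cong\pi$ would be $\theta_0$-stable, against Lemma \ref{lem:wall}. Next, let $H$ be the hyperplane spanned by a facet of $\overline{C(\pi)}$, and choose a general point $\theta_0$ of $H$ in this facet. If $H$ is not a wall, then $C(\delta_{\theta_0})$ is a neighbourhood of $\theta_0$, by Lemma \ref{lem:wall}. It meets $C(\pi)$, so it equals $C(\pi)$, which contradicts $\theta_0\notin C(\pi)$.

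Thus $C(\pi)$ is bounded by walls and meets no wall, so it is a chamber. Every chamber contains a generic $\theta$, and is then equal to $C(\delta_\theta)$.
\end{proof}

\subsection{The degrees of the extensions}

Let $\pi,\pi',\pi''$ be companions of $\delta$. Suppose that some $\theta'\in C(\pi')$ lies between points $\theta\in C(\pi)$ and $\theta''\in C(\pi'')$ on a line segment. Corollary \ref{cor:comp} gives $T_\theta T_{\theta'}\pi''\cong T_\theta\pi''$, so
\begin{equation}\label{eq:add}
k(\pi,\pi'')=k(\pi,\pi')+k(\pi',\pi'').
\end{equation}
By (R3), $D\pi$ is stable and $\Ext_G^{a+n}(\pi,D\pi)\ne0$. Hence $D\pi$ is a companion of $\pi$, with
\begin{equation}\label{eq:opp}
C(D\pi)=-C(\pi),\qquad k(\pi,D\pi)=n .
\end{equation}

\begin{lem}\label{lem:adj}
If the chambers $C(\pi_+)$ and $C(\pi_-)$ are adjacent along a wall $H$, then $k(\pi_+,\pi_-)=m(H)$.
\end{lem}
\begin{proof}
Choose $\theta_\pm\in C(\pi_\pm)$. For small $\epsilon>0$, the segment from $\theta_++\epsilon\theta_-$ to $-\theta_++\epsilon\theta_-$ runs from $C(\pi_+)$ through $C(\pi_-)$ to $C(D\pi_+)$. Writing $k=k(\pi_+,\pi_-)$, we get $k(\pi_-,D\pi_+)=n-k$ from \eqref{eq:add} and \eqref{eq:opp}.

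Let $\theta_0$ be a general point of $H$ in the common facet. Both $\pi_+$ and $\pi_-$ are $\theta_0$-semistable. Since $\theta_0-\epsilon\theta_+\in C(\pi_-)$, Theorem \ref{thm:irr} shows that
\[
T_{\theta_0}D\pi_+\cong\pi_-[k-n].
\]
Let $(M,\omega_0)$ be the $\theta_0$-support of $\pi_+$, with $\pi_+\subset I_P\omega_0$. As $I_P\omega_0$ is $\theta_0$-semistable, (R1) and (R3) give
\begin{equation}\label{eq:serre}
\begin{aligned}
\Ext_M^i(r_P\pi_+,\omega_0)^*&\cong\Ext_G^i(\pi_+,I_P\omega_0)^*\cong\Ext_G^{a+n-i}(I_P\omega_0,D\pi_+)\\
&\cong\Ext_G^{a+k-i}(I_P\omega_0,\pi_-)\cong\Ext_M^{a+k-i}(\omega_0,r_{\bar P}\pi_-).
\end{aligned}
\end{equation}
By Lemma \ref{lem:support}.a and Proposition \ref{prop:rigid}, the groups $E^*(r_P\pi_+,\omega_0)$ and $E^*(\omega_0,r_{\bar P}\pi_-)$ for $M$ are concentrated in degree $0$. The first is nonzero, and by \eqref{eq:serre} so is the second. By Lemma \ref{lem:E}.a, the Ext-groups at both ends of \eqref{eq:serre} have extreme degrees $0$ and $\dim V_M=a+\crk M$. Comparing the two ends gives $k=\crk M$.

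We have also found that $\omega_0\le r_{\bar P}\pi_-$. By Lemma \ref{lem:support}.c, the $\theta_0$-support of $\pi_-$ has corank at least $\crk M$, and by symmetry the two coranks are equal. One of $\pi_+,\pi_-$ is $\delta_{\theta_0}$, by Theorem \ref{thm:irr}. So Lemma \ref{lem:wall} gives $\crk M=m(H)$.
\end{proof}

We can now prove the main result, without any condition on the centre.

\begin{thm}\label{thm:main}
Let $\pi,\pi'$ be companions of $\delta$. Then $E^*(\pi,\pi')$ is one-dimensional and lies in degree $\sum_Hm(H)$, where $H$ runs over the walls which separate $C(\pi)$ from $C(\pi')$. The weights of all the walls add up to $n$.
\end{thm}
\begin{proof}
Choose a segment from $C(\pi)$ to $C(\pi')$ which crosses the separating walls one at a time. The first statement follows from Proposition \ref{prop:comp}.b, \eqref{eq:add} and Lemma \ref{lem:adj}. For the second, take $\pi'=D\pi$ and use \eqref{eq:opp}.
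\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Lemma \ref{lem:wall}, Proposition \ref{prop:chambers} and Theorem \ref{thm:main} give everything except the statement about Aubert duality. For $\theta\in C(\pi)$, no term is discarded in $t_{-\theta}(\pi)$. By (R4) and Proposition \ref{prop:formula}, the Aubert dual of $\pi$ is therefore $\pi_{-\theta}$, the companion with chamber $-C(\pi)$.
\end{proof}

\subsection{Hooks and poles of the \texorpdfstring{$\mu$}{mu}-function}

Let $M$ be a maximal Levi subgroup, and let $\chi_s$ be the $s$-th power of the modulus character of $P=MU$. For irreducible $\rho\in\cR(M)$, the standard intertwining operators at $\rho\otimes\chi_s$ satisfy $J_{P|\bar P}\circ J_{\bar P|P}=j(\rho\otimes\chi_s)$, and $\mu$ is a positive multiple of $j^{-1}$ \cite{Wal,Li1,FS}. The meromorphic function $s\mapsto j(\rho\otimes\chi_s)$ depends only on the cuspidal support of $\rho$. This follows from the functoriality and the product formulas in \cite[\S IV.1, \S IV.3]{Wal}.

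\begin{prop}\label{prop:mu}
Let $(M,\omega)$ be a hook of $\delta$ with $M$ maximal. Then no other discrete series has this hook, and $\mu(\omega\otimes\chi_s)$ has a pole at $s=0$.
\end{prop}
\begin{proof}
Let $\theta_0$ be a general point of $H_\omega$ and put $\omega_0=\omega_{\theta_0}$. Let $\pi_+=\delta_{\theta_0}$ and $\pi_-$ be the companions on the two sides of the wall at $\theta_0$. By Lemma \ref{lem:wall}, $\omega_0$ is $\theta_0$-stable and $\pi_+\subset I_P\omega_0$ for a suitable $P$. The proof of Lemma \ref{lem:adj} shows that $\omega_0\le r_{\bar P}\pi_-$, so $\pi_-\subset I_{\bar P}\omega_0$ by \eqref{eq:split}.

For $Q,Q'\in\{P,\bar P\}$, the constituents of $\theta_0$-slope $0$ in $r_QI_{Q'}\omega_0$ are the $w\omega_0$ with $w\in N_G(M)/M$, by Lemma \ref{lem:ind}.a. If $w\ne1$, then $\nu(w\omega_0)=-\nu(\omega_0)\ne0$. So $\omega_0$ has multiplicity one in $r_QI_{Q'}\omega_0$. It follows that $\pi_+$ and $\pi_-$ are the only irreducible subrepresentations of $I_P\omega_0$ and $I_{\bar P}\omega_0$, respectively. Hence $(M,\omega)$ determines their common discrete series companion $\delta$, and $I_P\omega_0\not\cong I_{\bar P}\omega_0$.

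Suppose that $J_{\bar P|P}(\omega_0\otimes\chi_s)$ has a pole at $s=0$. Its leading Laurent coefficient, followed by evaluation at $1$, gives a surjection $r_{\bar P}I_P\omega_0\to\omega_0$. This map vanishes on the functions supported in $P\bar U$, because for them the defining integral has compact support. Those functions already contribute one copy of $\omega_0$, which contradicts multiplicity one. So $J_{\bar P|P}$ is regular at $s=0$, and likewise $J_{P|\bar P}$. They are not isomorphisms, hence $j(\omega_0)=0$. Finally, $\omega$ and $\omega_0$ have the same cuspidal support.
\end{proof}

\subsection{Examples}

\begin{ex}
Let $G$ be reductive and let $\delta$ be the Steinberg representation. The cuspidal support is regular, so $\Theta\cong V_G^\perp$. Every Jacquet module of $\delta$ is a twist $\omega$ of a Steinberg representation, and $H_\omega$ has codimension $\crk M$. The hooks thus come from the $n$ standard maximal Levi subgroups, and the walls are independent. The $2^n$ companions are the generalized Steinberg representations, and Theorem \ref{thm:main} becomes the complex case of the formula of \cite{Dat2,Orl}.
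\end{ex}

\begin{ex}
Let $G$ be the split group $SO_7(F)$ and $\sigma=|\cdot|^{3/2}\otimes|\cdot|^{1/2}\otimes|\cdot|^{1/2}$. Then $n=3$ and $\theta(\sigma)=(u,v,v)$. There are two discrete series with this support. The first has the single exponent $(\frac32,\frac12,-\frac12)$. The second has the exponents $(\frac32,\frac12,-\frac12)$, $(\frac12,\frac32,\frac12)$ and twice $(\frac32,\frac12,\frac12)$.

Both have the wall $u=0$ with weight $2$, whose hook is the representation $|\cdot|^{3/2}\otimes\mathrm{St}$ of $GL_1\times GL_2$. The remaining wall has weight $1$. It is $u+v=0$ for the first representation and $v=0$ for the second. So the arrangement depends on $\delta$ and not only on its cuspidal support.
\end{ex}

\begin{ex}
Let $G$ be the split group $SO_{11}(F)$, and let $\sigma$ be the unramified character with exponents $(\frac52,\frac32,\frac32,\frac12,\frac12)$. Then $n=5$ and $\theta(\sigma)=(t,u,u,v,v)$. A discrete series of a Levi subgroup with support in $\fc$ is given by segments, together with a partition into distinct even parts. Listing these shows that the only possible walls are $t=0$, of weight at most $2$, and
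\[
u=0,\qquad t+u=0,\qquad u+v=0,\qquad t+u+v=0,
\]
of weight $1$. By Theorem \ref{thm:B}.a, every discrete series with this support has at least four walls in the three-dimensional space $\Theta$. In particular its companions do not form a cube.
\end{ex}

\end{document}
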